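\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Hom}{Hom}
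\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Prime Ideals of Finite Projective Dimension]{Prime Ideals of Finite Projective Dimension in the Spectra of Noetherian UFDs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $e\geq 1$, we construct a Cohen--Macaulay local UFD with prime ideals $P$ and $Q$, both of finite projective dimension, such that $\height(P+Q)=\height P+\height Q+e$. We also construct a noncatenary local UFD $A$ with an ideal $I$ of finite projective dimension such that $\height I+\dim A/I=\dim A-e$. Thus the dimension inequality, the strong intersection conjecture, and the grade conjecture of Peskine and Szpiro fail by arbitrarily large amounts, even for cyclic modules over UFDs. In addition, we characterize the supports of modules of finite projective dimension over Cohen--Macaulay isolated singularities, and we find the exact numerical statement that replaces the strong intersection conjecture.
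\end{abstract}

\maketitle

\section{Introduction}

How strongly do good algebraic properties restrict the partially ordered set of prime ideals of a Noetherian ring? Heitmann \cite{H79} showed that the Noetherian property alone excludes no finite poset, and he later constructed noncatenary unique factorization domains (UFDs) \cite{H93}. Colbert and Loepp \cite{CL} found every finite poset inside the spectrum of a Noetherian UFD. Baron and Loepp \cite[Theorem 8.1]{BL} then determined which finite posets have a saturated embedding into the spectrum of a local UFD of the same dimension. Apart from the existence of a least and a greatest element, they found just one obstruction: an element that covers an element of height one must have height two.

That obstruction is the principal ideal theorem, and it has a homological source. A local domain is a UFD exactly when its height one prime ideals have finite projective dimension (see \cite{MacRae}). One is therefore led to ask what finite projective dimension forces on the spectrum in greater heights. The expected answer is more than fifty years old. Let $R$ be a local ring, and let $M$ and $N$ be nonzero finitely generated $R$-modules such that $\pd M<\infty$ and $M\otimes N$ has finite length. Peskine and Szpiro \cite{PS73,PS74} stated the following conjectures, the last of which goes back to Auslander.
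\begin{enumerate}
\item[(a)] \emph{The dimension inequality}: $\dim M+\dim N\leq \dim R$.
\item[(b)] \emph{The strong intersection conjecture}: $\dim N\leq \grade M$.
\item[(c)] \emph{The grade conjecture}: $\grade M+\dim M=\dim R$.
\end{enumerate}
For $M=R/P$ with $P$ prime, (b) says that $P$ cuts every closed set as if it had $\height P$ generators. Statement (c) holds over catenary local domains, and it predicts that modules of finite projective dimension cannot detect the failure of catenarity.

The conjectures hold over regular local rings by Serre's height inequality \cite{Serre}, for graded modules \cite{PS74}, for modules of grade one \cite{Foxby}, and over hypersurfaces in equicharacteristic or unramified regular local rings \cite{Hochster}. The weaker inequality $\dim N\leq\pd M$ is the Intersection Theorem \cite{PS73,R87}. Dutta, Hochster, and McLaughlin \cite{DHM} disproved the accompanying conjecture on the vanishing of intersection multiplicities, but their module has finite length and so satisfies (a), (b), and (c). The three conjectures are discussed as open problems in \cite{R12,Beder}. We show that they fail even for the objects closest to principal prime ideals.

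\medskip
{\bf Main Theorem} (Theorem \ref{main}) Let $e$ be a positive integer.
\begin{enumerate}
\item There is a Cohen--Macaulay local UFD $A$ with prime ideals $P$ and $Q$, both of finite projective dimension, such that
\[\dim A=\height(P+Q)=\height P+\height Q+e.\]
\item There is a local UFD $A$ with a proper ideal $I$ of finite projective dimension such that
\[\grade I+\dim A/I=\height I+\dim A/I=\dim A-e.\]
\end{enumerate}

\noindent Part (1) contradicts (a) and (b), and part (2) contradicts (c). The ideal in (2) cannot be prime, since the covering condition of Baron and Loepp does extend to all prime ideals of finite projective dimension (Proposition \ref{cover}).

We also determine what is true. Over a Cohen--Macaulay isolated singularity, the only obstruction to supporting a module of finite projective dimension lies in the Grothendieck group. For a prime ideal, it is the rational class of that prime in the Chow group (Theorem \ref{supports}). Moreover, once $\grade M\geq2$, the only relation between $\dim N$ and the numbers $\grade M$ and $\pd M$ is the Intersection Theorem (Theorem \ref{triples}). Two corollaries show that Hochster's theorem on hypersurfaces fails in codimension two, and that two modules of finite projective dimension can have negative intersection multiplicity. We know of no earlier counterexample to (a), (b), or (c), though we cannot rule out one in a very recent preprint.

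The proof has three stages. The first extends a sheaf on an open subset of $\Spec(R)$ to a module of finite projective dimension. The closest earlier work is that of Roberts and Srinivas \cite{RS}, who produced modules of \emph{finite length} and finite projective dimension. From them we take the ideas of using the theorem of Thomason and Trobaugh \cite{TT} and of removing unwanted homology with Koszul complexes. The modules obtained at this stage need not be c yclic, and they may have embedded primes. In the second stage we replace one of them by a domain $B$. We shrink the ground field until a given curve becomes a complete intersection of very high degree. A conjugate copy of that curve then supplies enough generators to remove the embedded prime without destroying the multiplication. In the third stage we use the gluing and UFD theorems of Colbert and Loepp to descend our ideals to UFDs.

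Section \ref{prelim} collects homological background. The three stages are carried out in Sections \ref{modules}, \ref{domain}, and \ref{ufd}. The Main Theorem and the two characterizations are proved in Section \ref{final}.

\medskip
\noindent{\bf Notation and Conventions}. Rings are commutative and Noetherian. Modules are finitely generated, except for local cohomology modules. We write $(R,\m)$ for a local ring and $G_0(R)$ for its Grothendieck group. Complexes are indexed homologically, with $G[i]_j=G_{j-i}$, and maps of complexes are taken in the derived category. A complex over a local ring \emph{lies in degrees} $[a,b]$ if it is isomorphic to a complex of finite free modules concentrated in those degrees. It is \emph{perfect} if this holds for some $a$ and $b$. If $U\subseteq \Spec(R)$ is open, $G|_U$ is the associated complex of sheaves on $U$. The \emph{punctured spectrum} of $R$ is $\Spec(R)\setminus\{\m\}$.

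\section{Homological Preliminaries}\label{prelim}

We begin with three known results.

\begin{theorem}[The Intersection Theorem, \cite{PS73,R87}]\label{IT}
If $M$ and $N$ are nonzero modules over a local ring and $M\otimes N$ has finite length, then $\dim N\leq \pd M$.
\end{theorem}

\begin{lemma}[The Acyclicity Lemma, {\cite[Lemme I.1.8]{PS73}}]\label{acyclic}
Let $F$ be a complex over a local ring that lies in degrees $[0,n]$, and let $x_1,\dots,x_n$ be a regular sequence. If $H_i(F)$ is supported in $V(x_1,\dots,x_n)$ for all $i>0$, then $H_i(F)=0$ for all $i>0$.
\end{lemma}

\begin{theorem}[{\cite[Key Proposition 5.2.2]{TT}}]\label{TT}
Let $R$ be a local ring and let $U\subseteq\Spec(R)$ be open. A perfect complex on $U$ is isomorphic to the restriction of a perfect complex over $R$ if and only if its class in $K_0(U)$ is an integer multiple of $[\cO_U]$.
\end{theorem}

\begin{definition}
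A homomorphism of $R$-modules is a \emph{stable isomorphism} if its mapping cone is perfect.
\end{definition}

Equivalently, it becomes an isomorphism in the quotient of the bounded derived category by the perfect complexes. The following properties are immediate from this description.

\begin{lemma}\label{stable}
Let $\theta:M\to L$ be a stable isomorphism over a local ring $R$.
\begin{enumerate}
\item If $\theta$ is onto, then $\ker\theta$ has finite projective dimension.
\item If $\sigma:M\to L$ factors through a module of finite projective dimension, then $\theta+\sigma$ is a stable isomorphism.
\item If $R$ is finite and free over a subring, then $\theta$ is a stable isomorphism over that subring.
\end{enumerate}
Moreover, if the two outer maps in a morphism of short exact sequences are stable isomorphisms, then so is the middle map.
\end{lemma}

The next proposition is a standard consequence of Theorem \ref{IT}. We include it because it shows how much of the obstruction in \cite{BL} survives in greater heights.

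\begin{prop}\label{cover}
Let $P$ be a prime ideal of a local ring $A$ such that $V(P)$ is the support of a module $M$ of finite projective dimension. Then $\height Q=\height P+\height(Q/P)$ for every prime ideal $Q\supseteq P$. In particular, if $Q$ covers $P$, then $\height Q=\height P+1$.
\end{prop}

\begin{proof}
After localizing, it suffices to show that $\dim A\leq\height P+\dim A/P$. Let $T=\widehat A$, and let $\n$ be a minimal prime of $T$ with $\dim T/\n=\dim A$. Choose a prime $\fr$ minimal over $PT+\n$, a prime $\p\subseteq\fr$ minimal over $PT$, and a minimal prime $\n'\subseteq\p$ of $T$. Then $\height\p=\height P$. Theorem \ref{IT}, the Auslander--Buchsbaum formula, and the catenarity of $T$ give
\[\height(\fr/\n)\leq\pd(M\otimes T_\fr)\leq\depth T_\fr\leq\height(\fr/\n')\leq\height P+\height(\fr/\p).\]
Adding $\dim T/\fr$ yields $\dim A\leq\height P+\dim T/\p\leq\height P+\dim A/P$.
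\end{proof}

\section{Module Construction}\label{modules}

In this section, we turn the perfect complexes given by Theorem \ref{TT} into modules. Let $(R,\m)$ be a local ring, let $x=x_1,\dots,x_n$ be a sequence in $\m$, and let $U=\Spec(R)\setminus V(x)$. Let $K_s$ be the Koszul complex on $x_1^s,\dots,x_n^s$. It lies in degrees $[0,n]$, it is acyclic on $U$, and its dual is $K_s[-n]$.

\begin{lemma}\label{koszul}
Let $G$ be a complex, and suppose that $c_1,\dots,c_r\in H_i(G)$ map to zero in $H^{-i}(U,G|_U)$. Then for large $s$ there is a map $K_s^r[i]\to G$ that sends the standard generators of $H_0(K_s^r)$ to $c_1,\dots,c_r$.
\end{lemma}

\begin{proof}
The sequence $H_i(\mathrm R\Gamma_{(x)}G)\to H_i(G)\to H^{-i}(U,G|_U)$ is exact. Its first term is $\varinjlim_s\Hom(K_s[i],G)$, and its first map is evaluation at the generator.
\end{proof}

The first of the next two lemmas removes homology in negative degrees. It is a variant of an approximation argument of Lipman and Neeman \cite{LN}. The second shortens a complex from above.

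\begin{lemma}\label{bottom}
Let $F$ be a perfect complex with $H_i(F)|_U=0$ for all $i<0$. Then there is a perfect complex $F'$ with $F'|_U\cong F|_U$ and $H_i(F')=0$ for all $i<0$.
\end{lemma}

\begin{proof}
Consider the truncation triangle $\tau_{\geq0}F\to F\to G$. The complex $\mathrm R\Hom(F,G)$ is acyclic on $U$. Applying Lemma \ref{koszul} to it shows that $F\to G$ factors through $F\to F\otimes K_s$ for some $s$. Let $F'$ be the fiber of the latter map. Then $F'$ is perfect, and $F'\to F$ lifts to a map $f:F'\to\tau_{\geq0}F$ that is an isomorphism on $U$.

Suppose that the least $i$ with $H_i(F')\neq0$ is negative. The fiber $C$ of $f$ is acyclic on $U$, and $H_i(C)\to H_i(F')$ is onto. By Lemma \ref{koszul}, there is a map $K_t^r[i]\to C$ whose composite with $C\to F'$ is onto on $H_i$. The cone of this composite is perfect, agrees with $F'$ on $U$, and has no homology in degrees at most $i$. Since the composite factors through $C$, the map $f$ extends to the cone. We replace $F'$ by the cone and repeat. The process ends after finitely many steps.
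\end{proof}

\begin{lemma}\label{top}
Let $F$ lie in degrees $[0,p]$ with $p\geq n$, and suppose that $\Ext^p_U(F|_U,\cO_U)=0$. Then there is a map $F\to K_s^r[p-n]$ whose fiber lies in degrees $[\min(0,p-n-1),\,p-1]$.
\end{lemma}

\begin{proof}
The dual $F^*$ lies in degrees $[-p,0]$, and $H^p(U,F^*|_U)=0$. By Lemma \ref{koszul}, there is a map $K_s^r[-p]\to F^*$ that is onto on $H_{-p}$. Its cone lies in degrees $[-p,\max(0,n+1-p)]$ and has no homology in degree $-p$. Hence the minimal free model of the cone begins in degree at least $1-p$. Now dualize.
\end{proof}

\begin{theorem}[The Extension Theorem]\label{extension}
Suppose that $x$ is a regular sequence. Let $\cF$ be a coherent sheaf on $U$ whose stalks have finite projective dimension. Assume that $[\cF]\in\mathbb Z[\cO_U]$ in $K_0(U)$ and that $\Ext^p_U(\cF,\cO_U)=0$ for all $p>n$. Then there is an $R$-module $M$ with $M|_U\cong\cF$ and $\pd M\leq n$.
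\end{theorem}

\begin{proof}
By Theorem \ref{TT} and Lemma \ref{bottom}, $\cF\cong F|_U$ for a complex $F$ that lies in degrees $[0,p]$ for some $p$. If $p>n$, Lemma \ref{top} replaces $F$ by a complex in degrees $[0,p-1]$ with the same restriction to $U$. So we may assume that $F$ lies in degrees $[0,n]$. By Lemma \ref{acyclic}, $F$ resolves $M=H_0(F)$.
\end{proof}

On the punctured spectrum of a Cohen--Macaulay ring, the vanishing hypothesis is automatic.

\begin{corollary}\label{punctured}
Let $R$ be a Cohen--Macaulay local ring of dimension $d\geq1$ with punctured spectrum $U$. Let $\cF$ be a coherent sheaf on $U$ whose stalks have finite projective dimension. Then $\Ext^p_U(\cF,\cO_U)=0$ for all $p\geq d$. Moreover, $\cF$ extends to an $R$-module of finite projective dimension if and only if $[\cF]\in\mathbb Z[\cO_U]$.
\end{corollary}

\begin{proof}
By the Auslander--Buchsbaum formula, $\mathcal{E}xt^j(\cF,\cO_U)$ is supported at primes of height at least $j$. Its support in $U$ therefore has dimension at most $d-1-j$. The local-to-global spectral sequence gives the vanishing. The condition on $[\cF]$ is clearly necessary. It is sufficient by Theorem \ref{extension}, with $x$ a system of parameters.
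\end{proof}

Note that $[\cF]=0$ whenever $\cF$ is the cokernel of an injective endomorphism of a sheaf whose stalks have finite projective dimension. This will be our source of examples. For the next section, we need the following form of the corollary.

\begin{lemma}\label{model}
Let $R$ and $U$ be as in Corollary \ref{punctured}, with $U$ regular. Let $O$ be an $R$-module of depth at least two with $[O|_U]=0$ in $K_0(U)$. Then there is a stable isomorphism $\theta:O\to L$ with $L$ of finite length.
\end{lemma}

\begin{proof}
Choose $M$ of finite projective dimension with $M|_U\cong O|_U$. Since $O=\Gamma(U,O|_U)$, we obtain a map $M\to O$ with kernel $H^0_\m(M)$. Apply Lemma \ref{top} to $M$, with $p=n=d$ and $x$ a system of parameters. This gives a map $\psi:M\to V=(R/(x_1^s,\dots,x_d^s))^r$ whose fiber $F$ lies in degrees at most $d-1$. The top homology of $F$ is $H_0(F)=\ker\psi$, and so
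\[H^0_\m(\ker\psi)=H_0(\mathrm R\Gamma_\m F)=H_d(F\otimes H^d_\m(R))=0.\]
Thus $M\to O\oplus V$ is injective. Its cokernel $L$ vanishes on $U$, so it has finite length. Since $M$ and $V$ have finite projective dimension, the induced map $O\to L$ is a stable isomorphism.
\end{proof}

\section{Local Domain Construction}\label{domain}

For a field $F$ and an integer $n\geq2$, let $R_F$ be the localization of
\[F[a_0,\dots,a_{n-1},b_0,\dots,b_{n-1}]/(a_ib_j-a_jb_i\mid 0\leq i<j\leq n-1)\]
at its irrelevant maximal ideal. We write $\m$ for the maximal ideal of $R_F$, whatever the field. This is the cone over $\mathbb P^1\times\mathbb P^{n-1}$, with $a_i=uz_i$ and $b_i=vz_i$. It is a Cohen--Macaulay domain of dimension $n+1$ with an isolated singularity. The prime ideals $(a)=(a_0,\dots,a_{n-1})$ and $(b)=(b_0,\dots,b_{n-1})$ have height one, their quotients are regular, and their sum is $\m$. If $F/k$ is finite, then $R_F=R_k\otimes_kF$ is finite and free over $R_k$.

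Our goal in this section is to construct a domain of finite projective dimension over some $R_k$ that is supported in codimension two and meets $V(a)$ only at $\m$. Fix $n\geq3$. Let
\[E=\C(\lambda,\alpha_1,\dots,\alpha_{n-2},\gamma,\varepsilon)\]
be a rational function field, and let
\[O=R_E/(b_0-\lambda a_0,\dots,b_{n-1}-\lambda a_{n-1},\,a_1-\alpha_1a_0)=E[a_0,a_2,\dots,a_{n-1}]_{(a_0,a_2,\dots,a_{n-1})}.\]

We recursively define quotients $O_2,\dots,O_{n-1}$ of $O$, beginning with $O_2=O$. Each $O_i$ will be Cohen--Macaulay of dimension $n+1-i\geq2$, and will be the quotient of an $R_E$-module by a regular element. For $O_2$ this element is $a_1-\alpha_1a_0$. Given $O_i$, Lemma \ref{model} provides a stable isomorphism $\theta_i:O_i\to L_i$ with $L_i$ of finite length. If $i\leq n-2$, choose $q_i\geq1$ so that $\m^{q_i}$ kills $L_2,\dots,L_i$, and set
\[h_i=a_i^{q_i}-(\alpha_ia_0)^{q_i},\qquad O_{i+1}=O_i/h_iO_i.\]

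Let $L=L_2\oplus\dots\oplus L_{n-1}$. Fix an ideal $\fc$ generated by a homogeneous system of parameters with complex coefficients, such that $\fc L=0$. Fix also an integer $T$ with $\m^T\subseteq\fc$. We use the same letter $\fc$ over every subfield of $E$ that contains $\C$.

Now let $q\geq T$ be a multiple of $q_2,\dots,q_{n-2}$, and set
\[h_{n-1}=a_{n-1}^q-\gamma a_0^q,\qquad J=(h_2,\dots,h_{n-1})O.\]
It is essential that $E$, $L$, $\fc$, and $T$ do not depend on $q$.

\begin{lemma}\label{theta}
There is a stable isomorphism $\Theta:J\to L$ of $R_E$-modules with $\Theta(J^2)=0$.
\end{lemma}

\begin{proof}
Define $\Theta(\sum h_if_i)=(\theta_i(f_i))_i$ for $f_i\in O$. For all $i$ and $l$, we have $\theta_i(h_lO)=0$. Indeed, $h_l$ kills $L_i$ if $l\geq i$, and $h_l$ is zero in $O_i$ if $l<i$. The $h_i$ form a regular sequence on $O$, so all relations among them have coefficients in $J$. Hence $\Theta$ is well defined, and it kills $J^2$. It carries $(h_2,\dots,h_i)O$ into $L_2\oplus\dots\oplus L_i$, and the induced maps on successive quotients are the $\theta_i$. By Lemma \ref{stable}, $\Theta$ is a stable isomorphism.
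\end{proof}

We now shrink the ground field. Let $\alpha_{n-1}$ be a $q$th root of $\gamma$. Put $\alpha_0=\alpha_n=1$ and $a_n=a_0$. For $0\leq i\leq n-1$, define
\[\xi_i=\frac{\alpha_{i+1}}{\lambda\alpha_i},\qquad x_i=a_{i+1}^{2q}-\xi_i^{2q}b_i^{2q}.\]
Let $k=\C(\varepsilon^2,\xi_0^{2q},\dots,\xi_{n-1}^{2q})\subseteq E$, and let $\w=(x_0,\dots,x_{n-1})R_k$.

\begin{lemma}\label{curve}
With this notation, the following hold.
\begin{enumerate}
\item $[E:k]=n2^{n+1}q^{n-1}$.
\item The ideal $\w$ is prime, and $x_0,\dots,x_{n-1}$ is a regular sequence.
\item $\w O\subseteq\m^qJ$.
\item For $f,g\in R_k$, the element $f+\varepsilon g$ of $O$ is in $J$ if and only if $f,g\in\w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_0=\C(\varepsilon^2,\lambda,\alpha_1,\dots,\alpha_{n-1})$. The $\xi_i$ generate a subgroup of index $n$ in the group of Laurent monomials in $\lambda,\alpha_1,\dots,\alpha_{n-1}$. Thus $[E_0:k]=n(2q)^n$. The field $E_0(\varepsilon)=E(\alpha_{n-1})$ has degree $2$ over $E_0$ and degree $q$ over $E$. This proves (1).

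Consider the subscheme of $\mathbb P^1_k\times\mathbb P^{n-1}_k$ defined by the equations $(uz_{i+1})^{2q}=\xi_i^{2q}(vz_i)^{2q}$, with indices modulo $n$. If any one coordinate vanished at a point of this subscheme, then all the $z_i$ would vanish. So the subscheme lies in the open torus. There it is the generic fiber of the isogeny of tori over $\C(\varepsilon^2)$ given by the characters $\xi_i^{2q}$, and hence it equals $\Spec(E_0)$. It follows that $\w$ has height $n$ and that $R_k/\w$ is a one-dimensional Cohen--Macaulay ring whose punctured spectrum is one reduced point. This proves (2). It also shows that $\w$ is the kernel of the map
\[\rho:R_k\longrightarrow E_0[a_0]_{(a_0)},\qquad a_i\mapsto\alpha_ia_0,\quad b_i\mapsto\lambda\alpha_ia_0.\]

In $O$, the element $x_i$ is a constant multiple of $(a_{i+1}/\alpha_{i+1})^{2q}-(a_i/\alpha_i)^{2q}$. Thus $\w O$ is generated by the elements $a_i^{2q}-\alpha_i^{2q}a_0^{2q}$ with $2\leq i\leq n-1$. Each of these is the product of $h_i$ and a form of degree at least $q$. This proves (3), and with it the ``if'' direction of (4). Finally, the substitution $a_i\mapsto\alpha_ia_0$ defines a map $O/J\to E_0(\varepsilon)[a_0]_{(a_0)}$ that sends $f+\varepsilon g$ to $\rho(f)+\varepsilon\rho(g)$. Since $\varepsilon\notin E_0$, the ``only if'' direction follows.
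\end{proof}

We can now prove the main result of this section. The map $\Theta$ need not be onto, and the exponent $n-1$ in Lemma \ref{curve}(1) is what allows us to correct this.

\begin{theorem}\label{B}
Let $n\geq3$. There is a finitely generated field extension $k$ of $\C$ and a finite $R_k$-algebra $B$ such that
\begin{enumerate}
\item $B$ is a local domain of dimension $n-1$ with residue field $k$,
\item $B$ has finite projective dimension over $R_k$, and
\item there are an integer $w\geq1$ and a nonzero $c\in k$ with $b_i^w=ca_i^w$ in $B$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $R=R_k$, and let $s=\lfloor 2q/T\rfloor-1$. Then $s\geq1$ and $\w\subseteq\m^{2q}\subseteq\fc^{s+1}$. The module $\fc^s/\fc^{s+1}$ is free over $R/\fc$ of rank $\binom{s+n}{n}$, which grows like a positive multiple of $q^n$. On the other hand, $L$ is an $R/\fc$-module, and
\[\dim_kL=n2^{n+1}q^{n-1}\dim_EL.\]
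We may therefore fix $q$ so large that there is an $R$-linear surjection $\pi:\fc^s/\fc^{s+1}\to L$.

Consider the $R$-submodules
\[Y^+=\varepsilon\fc^s+J\qquad\text{and}\qquad Y=R\cdot1+Y^+\]
of $O$. By Lemma \ref{curve}(4), $Y/J\cong R/\w\oplus\fc^s/\w$. The ideals $\w$ and $\fc$ are generated by regular sequences, so $Y/J$ has finite projective dimension. For $f\in R$, $g\in\fc^s$, and $j\in J$, define
\[\overline\Theta(f+\varepsilon g+j)=\Theta(j),\qquad\sigma(f+\varepsilon g+j)=\pi(g).\]
By Lemma \ref{curve}, an element of $Y$ determines $g$ modulo $\w\subseteq\fc^{s+1}$, and it determines $j$ modulo $\w O\subseteq\m^qJ\subseteq\ker\Theta$. Thus $\overline\Theta$ and $\sigma$ are well-defined $R$-linear maps $Y\to L$.

We apply Lemma \ref{stable}. The map $\overline\Theta$ is a stable isomorphism over $R$, because it extends $\Theta$ and $Y/J$ has finite projective dimension. The map $\sigma$ factors through $Y/J$, so $\overline\Theta+\sigma$ is a stable isomorphism as well. It is onto, since it sends $\varepsilon g$ to $\pi(g)$. Therefore
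\[B=\ker(\overline\Theta+\sigma)\]
has finite projective dimension over $R$.

We claim that $B$ is a subring of $O$. It contains $R\cdot1$, and so $B=R\cdot1+(B\cap Y^+)$. For $g,g'\in\fc^s$ and $j,j'\in J$, we have
\[(\varepsilon g+j)(\varepsilon g'+j')=\varepsilon^2gg'+(\varepsilon gj'+\varepsilon g'j+jj').\]
The first term is in $R\cdot1$, because $\varepsilon^2\in k$. The second is in $\fc J+J^2$, which is contained in $\ker\Theta$ by Lemma \ref{theta}. So the product of any two elements of $Y^+$ lies in $B$, and the claim follows.

The regular local ring $O$ is finite over $R$, and hence over $B$. Thus $B$ is a local domain of dimension $n-1$. Its residue field is $k$, because $Y^+\subseteq\m O$. Finally, $\lambda^{-n}=\xi_0\cdots\xi_{n-1}$, so (3) holds with $w=2qn$ and $c=\lambda^w$.
\end{proof}

\section{UFD Construction}\label{ufd}

In this section, we show how to move ideals from a reduced local ring to a UFD with the same completion. We use two theorems of Colbert and Loepp, both of which are also central to \cite{BL}. We state only the parts that we need.

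\begin{theorem}[{\cite[Theorem 2.14]{CLglue}}; see also {\cite[Theorem 4.1]{BL}}]\label{glue}
Let $(S,\m)$ be a reduced local ring containing $\Q$, with $|S|=|S/\m|$ uncountable. Then $S$ has a local subring $D$ that is a domain, satisfies the same hypotheses, and has $\widehat D=\widehat S$, such that $(\fr\cap D)S=\fr$ for every prime ideal $\fr$ of $S$ of positive height.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.13]{CL}}; see also the proof of {\cite[Theorem 7.11]{BL}}]\label{CLufd}
Let $(D,\m)$ be a local domain containing $\Q$, of depth at least two, with $|D|=|D/\m|$ uncountable. Then there is a local UFD $A\subseteq D$ with $\widehat A=\widehat D$ such that $(\fr\cap A)D=\fr$ for every prime ideal $\fr$ of $D$ of grade at least two.
\end{theorem}

The grade condition is stated in those papers in an equivalent form: $\fr$ is contained in no associated prime of a principal ideal.

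\begin{lemma}\label{descent}
Let $S$ be a reduced local ring, essentially of finite type over $\C$, of depth at least two. There is a local UFD $A\subseteq S$ with $\widehat A=\widehat S$ that has the following property. Suppose that an ideal $I$ of $S$ is obtained from prime ideals of grade at least two by finite sums and intersections. Then $(I\cap A)S=I$. Consequently, the ideals $I\cap A$ and $I$ have the same height, grade, and projective dimension, and $\dim A/(I\cap A)=\dim S/I$.
\end{lemma}

\begin{proof}
Both $S$ and its residue field have the cardinality of $\C$. Apply Theorem \ref{glue} and then Theorem \ref{CLufd} to obtain $A\subseteq D\subseteq S$. Both inclusions are faithfully flat, since the three rings have the same completion. If $\fr$ is a prime of $S$ of grade at least two, then $\fr=(\fr\cap D)S$, so $\fr\cap D$ also has grade at least two. Hence $\fr$ is extended from $A$. By flatness, finite sums and intersections of extended ideals are extended. The remaining assertions follow from faithful flatness and $\widehat A=\widehat S$.
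\end{proof}

\section{The Main Theorem and Two Characterizations}\label{final}

We now have everything that we need to prove our main result.

\begin{theorem}\label{main}
Let $e$ be a positive integer.
\begin{enumerate}
\item There is a Cohen--Macaulay local UFD $A$ with prime ideals $P$ and $Q$, both of finite projective dimension, such that $\dim A=\height(P+Q)=\height P+\height Q+e$.
\item There is a local UFD $A$ with a proper ideal $I$ of finite projective dimension such that $\grade I+\dim A/I=\height I+\dim A/I=\dim A-e$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $n\geq3$, and let $R=R_k$, $B$, $w$, and $c$ be as in Theorem \ref{B}. Choose $\nu\geq1$ elements of the maximal ideal of $B$ that generate $B$ as an $R$-algebra. Let $y=y_1,\dots,y_\nu$ be indeterminates, and let $(\Lambda,\n)$ be the local ring $R[y]_{(\m,y)}$. Then $B=\Lambda/\p$ for a prime ideal $\p$. The ring $\Lambda$ is a Cohen--Macaulay domain of dimension $n+1+\nu$, so
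\[\height\p=\nu+2.\]
The $R[y]$-module $B$ has a finite Koszul resolution by direct sums of copies of $B[y]$. Hence $\pd_\Lambda B$ is finite. Since $B$ is finite over $R$, the ideal $\p+\m\Lambda$ is $\n$-primary.

(1) Take $n=e+3$. Let $y'$ be a second list of $\nu$ indeterminates, and let $S=R[y,y']_{(\m,y,y')}$. Let $P=\p S$. Let $Q$ be the image of $P$ under the automorphism of $S$ that exchanges $y$ with $y'$, fixes each $a_i$, and doubles each $b_i$. Then $P$ and $Q$ are prime ideals of height $\nu+2$ and finite projective dimension.

For all $i$, we have $b_i^w-ca_i^w\in P$ and $2^wb_i^w-ca_i^w\in Q$. So the radical of $P+Q$ contains $\m$, and therefore it also contains $y$ and $y'$. Thus
\[\height(P+Q)=\dim S=n+1+2\nu=\height P+\height Q+e.\]
Lemma \ref{descent} transfers this to the primes $P\cap A$ and $Q\cap A$ of a local UFD $A$. The ring $A$ is Cohen--Macaulay because $\widehat A=\widehat S$.

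(2) Take $n=e+2$. Let $\q=(a)\Lambda$, so that $N=\Lambda/\q=k[b,y]_{(b,y)}$ is regular of dimension $n+\nu$. By Theorem \ref{B}(3), $\p+\q$ is $\n$-primary. Since $\depth B\geq1$, we have $\pd_\Lambda B\leq n+\nu$. Applying Lemma \ref{acyclic} over $N$ gives
\begin{equation}\label{tor}
\Tor_i^\Lambda(B,N)=0\quad\text{for all }i>0.
\end{equation}

Let $t=t_1,\dots,t_{n-1}$ be indeterminates, and let
\[S_0=\Lambda[t]/\q(t)=\Lambda\oplus\bigoplus_{\mu\neq0}Nt^\mu.\]
Let $S$ be the localization of $S_0$ at $(\n,t)$, and let $I=\p S$. The ring $S_0$ embeds in $\Lambda\times N[t]$. So $S$ is reduced, with two components of dimensions $n+1+\nu$ and $2n-1+\nu$. In particular, $\dim S=2n-1+\nu$. By \eqref{tor}, tensoring a finite free resolution of $B$ with $S$ gives a resolution of $S/I$. Thus $I$ has finite projective dimension.

The minimal primes of $I$ are $(\p,t)S$ and $\n S$. Both have quotients of dimension $n-1$, and their heights are $\nu+2$ and $n+\nu$. Moreover, $\nu+2$ general $k$-linear combinations of generators of $\p$ form a regular sequence on both $\Lambda$ and $N$, and hence on $S$. Therefore $\grade I=\height I=\nu+2$, and
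\[\height I+\dim S/I=n+1+\nu=\dim S-e.\]

It remains to check that Lemma \ref{descent} applies to $I$. Comparing the coefficients of each $t^\mu$ in $S_0$ shows that
\[I=(\p,t)S\cap(\p+\q)S.\]
The first ideal is prime and contains $I$, so it has grade at least two. Let $f$ and $f'$ be general $k$-linear combinations of generators of $\p$. By Bertini's theorem in characteristic zero, $N/(f,f')$ is regular away from its closed point. It is a complete intersection of dimension $n+\nu-2\geq2$, so it is normal and hence a domain. Thus $(\q,f,f')S$ is prime, and it contains the regular sequence $f,f'$. Finitely many general pairs generate $\p$, so $(\p+\q)S$ is a finite sum of such primes. Lemma \ref{descent} now gives the required UFD $A$ and ideal $I\cap A$.
\end{proof}

The UFD in part (2) is necessarily noncatenary. Our next theorem describes which closed sets are supports of modules of finite projective dimension. Its second part extends to all heights the familiar fact that, in a normal local domain, a height one prime is the radical of a principal ideal exactly when its divisor class is torsion.

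\begin{theorem}\label{supports}
Let $(R,\m)$ be a Cohen--Macaulay local ring of dimension at least two whose punctured spectrum $U$ is regular.
\begin{enumerate}
\item A nonempty proper closed subset of $\Spec(R)$ is the support of a module of finite projective dimension if and only if it is the support of a module whose class in $G_0(R)$ is torsion.
\item Suppose that $R$ is a quotient of a regular local ring, and let $P$ be a nonzero prime ideal. Then $V(P)$ is the support of a module of finite projective dimension if and only if $[V(P)]=0$ in the rational Chow group $A_*(R)_\Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
The ring $R$ is a normal domain. A torsion module of finite projective dimension has class zero in $G_0(R)$, which gives one direction of (1). Conversely, let $M$ have torsion class. Replacing $M$ by a direct sum of copies of itself, we may assume that $[M]=0$. Then $[M|_U]=0$ in $G_0(U)=K_0(U)$. By Corollary \ref{punctured}, $M|_U$ extends to a module $M'$ of finite projective dimension. If $\fc$ is a parameter ideal, then $M'\oplus R/\fc$ has finite projective dimension and the same support as $M$.

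For (2), we use the Riemann--Roch isomorphisms $\tau:G_0(-)_\Q\to A_*(-)_\Q$ \cite[\S\S18.3, 20.1]{Fulton}. They commute with closed immersions, and the top-dimensional term of $\tau([M])$ is the cycle of $M$. If $M$ has support $V(P)$ and torsion class, it follows that a positive multiple of $[V(P)]$ is zero.

Conversely, suppose that $[V(P)]=0$ in $A_*(R)_\Q$. The class $\tau^{-1}[V(P)]\in G_0(R/P)_\Q$ has rank one and maps to zero in $G_0(R)_\Q$. A positive multiple of it comes from $G_0(R/P)$. By taking syzygies, we can write that multiple as $[M_1]-j[R/P]$, where $M_1$ is an $R/P$-module and $j\geq0$. The rank of $M_1$ exceeds $j$, so $M_1$ has a free submodule of rank $j$. The quotient by that submodule has support $V(P)$ and torsion class in $G_0(R)$. Now apply (1).
\end{proof}

We next find exactly which numerical restrictions hold in the setting of the strong intersection conjecture.

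\begin{theorem}\label{triples}
Let $g$, $p$, and $r$ be nonnegative integers. There exist a local ring $R$ and nonzero $R$-modules $M$ and $N$ such that $M\otimes N$ has finite length, $\grade M=g$, $\pd M=p$, and $\dim N=r$ if and only if
\begin{enumerate}
\item $g\leq p$ and $r\leq p$, and
\item if $g\leq1$, then $r\leq g$.
\end{enumerate}
When these conditions hold, $R$ can be chosen to be a Cohen--Macaulay domain.
\end{theorem}

\begin{proof}
Condition (1) is necessary by the definition of grade and Theorem \ref{IT}. If $g=0$, then $M$ has full support by a theorem of Auslander and Buchsbaum, so $r=0$. If $g=1$, then the MacRae invariant of $M$ is a proper principal ideal $(f)$ with $V(f)\subseteq\Supp M$ \cite{MacRae,Foxby}. So $N/fN$ has finite length, and $r\leq1$.

Conversely, assume that (1) and (2) hold. If $r\leq g$, let $R$ be a regular local ring with regular system of parameters $x_1,\dots,x_p$. Take $M=R/(x_1,\dots,x_g)\oplus R/\m$ and $N=R/(x_{r+1},\dots,x_p)$.

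Otherwise, $2\leq g<r\leq p$. Let $R=R_\C$ be the ring of Section \ref{domain} with $n=p$. Let
\[O=R/(b_0,\dots,b_{p-1},a_0,\dots,a_{g-2}),\]
a regular quotient of codimension $g$ and dimension $p-g+1$. Let $x=x_1,\dots,x_p$ be general linear forms. They form a regular sequence, and $V(x)$ meets $V(a)$ only at $\m$. The open set $U=\Spec(R)\setminus V(x)$ is regular.

We have $[O|_U]=0$, because $O$ is the quotient of a module by the regular element $a_{g-2}$. The sheaves $\mathcal Ext^j(O|_U,\cO_U)$ vanish for $j\neq g$, and the support of $O|_U$ has dimension at most $p-g$. Hence $\Ext^j_U(O|_U,\cO_U)=0$ for all $j>p$. Theorem \ref{extension} gives a module $M$ with $\pd M\leq p$ and
\[\Supp O\subseteq\Supp M\subseteq\Supp O\cup V(x).\]
So $\grade M=g$, and $M\otimes R/(a)$ has finite length. Since $\dim R/(a)=p$, Theorem \ref{IT} forces $\pd M=p$. Let $N$ be any quotient of $R/(a)$ of dimension $r$.
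\end{proof}

We end with two further consequences of Corollary \ref{punctured}. The first shows that Hochster's theorem on hypersurfaces \cite{Hochster} does not extend to codimension two.

\begin{corollary}\label{ci}
Let $k$ be a field, let $l\geq2$, and let
\[R=k[[a_1,\dots,a_l,b_0,\dots,b_l]]\Big/\Big(\sum_{i=1}^la_ib_i,\ \sum_{i=1}^la_ib_{i-1}\Big).\]
Then $R$ is a complete intersection of codimension two, and it is a UFD if $l\geq6$. There are $R$-modules $M$ and $N$ such that $\pd M<\infty$, $M\otimes N$ has finite length, and $\dim M+\dim N=\dim R+1$.
\end{corollary}

\begin{proof}
The Jacobian matrix with respect to the $b_i$ has rows $(0,a_1,\dots,a_l)$ and $(a_1,\dots,a_l,0)$. So it has rank two off $V(a)$, which has dimension $l+1\leq2l-1$. Hence $R$ is a complete intersection of dimension $2l-1$ that is regular off $V(a)$. If $l\geq6$, then $R$ is regular in codimension three, and so it is a UFD by Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}.

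The support of $R/(b)$ meets $V(a)$ only at the closed point. Thus the stalks of $R/(b)$ on the punctured spectrum $U$ have finite projective dimension. Since $a_1$ is regular on $R/(b)$, Corollary \ref{punctured} gives a module $M$ of finite projective dimension that agrees with $R/(b,a_1)$ on $U$. It has dimension $l-1$. Take $N=R/(a)$.
\end{proof}

For the second, write $\chi(M,N)=\sum_i(-1)^i\operatorname{length}\Tor_i(M,N)$. In the example of \cite{DHM}, only one of the two modules has finite projective dimension. Roberts \cite{R91} obtained negative intersection multiplicities for pairs of perfect complexes. We can now obtain them for pairs of modules.

\begin{corollary}
Let $R=R_\C$ be the ring of Section \ref{domain} with $n=3$. There are $R$-modules $M$ and $M'$, both of finite projective dimension, such that $M\otimes M'$ has finite length, $\dim M+\dim M'=\dim R$, and $\chi(M,M')=-1$.
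\end{corollary}

\begin{proof}
Let $O=R/(a_1,b_1,a_2,b_2)$ and $O'=R/(a_0,b_0,a_1,b_1)$. Let $D=R/(b)$, and let $C=R/(a_2,b_2)$, which is a quadric cone. There is an exact sequence
\[0\longrightarrow D/a_2D\longrightarrow C/b_1C\longrightarrow O\longrightarrow0,\]
where the first map is multiplication by $a_1$. So $[O]=0$ in $G_0(R)$, and $[O']=0$ by symmetry. By Corollary \ref{punctured}, there are modules $M$ and $M'$ of finite projective dimension that agree with $O$ and $O'$ on the punctured spectrum $U$. Both have dimension two, and $\dim R=4$.

The function $\chi(-,M')$ is additive on modules whose support meets $\Supp O'$ only at $\m$. It vanishes on modules of finite length, since $M'$ has rank zero. The module $C$ has such a support, so $\chi(C/b_1C,M')=0$. Therefore
\[\chi(M,M')=\chi(O,M')=-\chi(D/a_2D,M').\]
On $U$, the module $D$ defines a Cartier divisor that meets $\Supp O'$ transversally along the $a_2$-axis. So $\Tor_i(D,M')$ has finite length for $i>0$, and $D\otimes M'$ agrees on $U$ with $\C[a_2]_{(a_2)}$. Tensoring with the Koszul complex on $a_2$ gives $\chi(D/a_2D,M')=1$.
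\end{proof}

The prime ideals in Theorem \ref{main}(1) have large height, because we adjoined variables to present $B$ as a quotient ring. We do not know whether a prime ideal of height two and finite projective dimension can violate the strong intersection conjecture.

\end{document}
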